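# Short Loops on Ricci-Flat Manifolds and the Failure of Uniform Pointwise Spectral Asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectral function $e(x,x,\lambda)$ of the Laplacian uniformly over non-collapsed Einstein manifolds, and show that short loops can destroy its asymptotics:

(i) some asymptotically locally Euclidean Ricci-flat $4$-manifolds trap waves for longer than any power of the frequency;

(ii) Ricci-flat K3 surfaces of volume one and bounded diameter have normalized eigenfunctions of size $\lambda^{2-o(1)}$. Hörmander's bound would be $\lambda^{3/2}$, and the heat kernel bound is $\lambda^{2}$.

## 0. Introduction

Let $-\Delta u_j=\lambda_j^2u_j$ be an orthonormal eigenbasis on a closed $d$-dimensional Riemannian manifold, and let $e(x,x,\lambda)=\sum_{\lambda_j\le\lambda}|u_j(x)|^2$. The theorem of Avakumović, Levitan and Hörmander [Hö] states that

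$$
e(x,x,\lambda)=\kappa_0\lambda^d+O(\lambda^{d-1}),\qquad\text{hence}\qquad \|u_j\|_\infty=O(\lambda_j^{(d-1)/2}),
\tag{0.1}
$$

where $(2\pi)^d\kappa_0$ is the volume of the unit ball.

If the operator is regular only at a small scale $\gamma(x)$, rescaling gives the weaker remainder $\lambda^{d-1}/\gamma(x)$. Near turning points and boundaries, Ivrii [Iv] traced such losses to short loops and improved the remainder by subtracting their contribution. We ask whether this is possible for non-collapsed Einstein manifolds, whose small scales come from curvature concentration. In dimension four the answer is negative:

(i) no correction term improves the rescaling estimate by a power of $\lambda$;

(ii) eigenfunctions attain the Sobolev exponent in every $L^p$, $p>2$, so neither (0.1) nor any of Sogge's estimates [So] is uniform.

Donnelly [Dn] proved that the constant in the eigenfunction bound is controlled by a two-sided sectional curvature bound and the injectivity radius. The bound survives for Lipschitz metrics [Sm] and fails for Hölder ones [KST]. Those counterexamples prescribe the coefficients freely, which the Einstein equation does not allow.

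Closed geodesics on K3 surfaces were studied in [GD, Ly, Ol], mainly with regard to minimization of length. We need a different kind of stability, namely transversal ellipticity of the Poincaré map. Our tools are Gaussian beams [BL, Ra], Donaldson's gluing of hyperkähler triples [Do, Fo] (see also [Ji]), and a variant of Hassell's argument with moving eigenvalues [Ha].

The result concerns uniformity: each single smooth metric satisfies (0.1). We determine exponents only, and do not remove the factor $\lambda^{o(1)}$.

## 1. Einstein manifolds

### 1.1 Main assumptions

Consider closed connected $d$-manifolds with

$$
\operatorname{Ric}=\Lambda g,\quad |\Lambda|\le d-1,\qquad \operatorname{Vol}\ge v>0,\qquad \operatorname{diam}\le D .
\tag{1.1}
$$

In this section $\lambda\ge1$, and constants depend only on $d,v,D,p$. The Bishop–Gromov inequality and the Li–Yau heat kernel bound [LY] give

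$$
e(x,x,\lambda)\le C\lambda^d,\qquad \|u_j\|_p\le C\lambda_j^{d(\frac12-\frac1p)}\quad(2\le p\le\infty,\ \lambda_j\ge1).
\tag{1.2}
$$

### 1.2 General theory

We first record what follows from known results.

**Proposition 1.1.** *Under condition (1.1),*

$$
\|e(\cdot,\cdot,\lambda)-\kappa_0\lambda^d\|_p\le C\begin{cases}\lambda^{d-1},&1\le p<4,\\ \lambda^{d-4/p},&4<p\le\infty,\end{cases}
\tag{1.3}
$$

*where $e$ is restricted to the diagonal.*

*Proof.* Let $\gamma(x)$ be the minimum of $1$ and the harmonic radius at $x$. The Einstein equation bounds all derivatives of the metric at this scale. The local form of (0.1), rescaled as in [Iv, §1.2], and (1.2) give

$$|e(x,x,\lambda)-\kappa_0\lambda^d|\le C\lambda^{d-1}\min(\gamma(x)^{-1},\lambda).$$

Jiang and Naber proved that $\operatorname{Vol}\{\gamma<r\}\le Cr^4$ [JN, §1.1]. Integration yields (1.3). $\square$

### 1.3 Main theorem and short loops

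Our main result is the following.

**Theorem 1.2.** *There exist Ricci-flat metrics $g_k$ on the K3 manifold, of volume $1$ and uniformly bounded diameter, with $L^2$-normalized eigenfunctions $u_k$ of frequencies $\lambda_k\to\infty$, points $x_k$, and numbers $\delta_k\to0$, such that*

$$
\int_{B(x_k,\lambda_k^{-1+\delta_k})}|u_k|^2\ge\lambda_k^{-\delta_k}.
\tag{1.4}
$$

*Consequently*

$$
\|u_k\|_p=\lambda_k^{2-4/p+o(1)}\qquad\text{for every }2\le p\le\infty .
\tag{1.5}
$$

At $\lambda=\lambda_k$ the function $e(x,x,\lambda)$ jumps by at least $|u_k(x)|^2$. Applying (1.5) with exponent $2p$, we obtain the following.

**Corollary 1.3.** *Let $4<p\le\infty$, and let $m_k(\cdot,\lambda)$ be any continuous $L^p$-valued functions of $\lambda$. The spectral functions $e_k$ of $g_k$ satisfy*

$$\sup_{|\lambda-\lambda_k|\le1}\|e_k(\cdot,\cdot,\lambda)-m_k(\cdot,\lambda)\|_p\ge\lambda_k^{4-4/p-o(1)}.$$

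Thus for $d=4$ the threshold $p=4$ and the exponents above it in (1.3) are optimal, whichever continuous main term is used.

The heart of the proof is a statement about a single non-compact manifold.

**Proposition 1.4.** *There are a Gibbons–Hawking space $Y$ with six centres and a compact set $\mathcal K\subset Y$ with the following property. For every $N$ there are arbitrarily large $\mu$ and functions $v\in C^\infty(Y)$, supported in $\mathcal K$, such that*

$$
\|v\|_2=1,\qquad \|(\Delta+\mu^2)v\|_2\le\mu^{-N}.
\tag{1.6}
$$

We prove it in Section 2. In Section 3 we insert $Y$ into a K3 surface and pass from quasimodes to eigenfunctions.

## 2. Short loops on a model space

### 2.1 Discussion

Along a geodesic in a Ricci-flat manifold the Jacobi operator has trace zero, so it cannot focus in all directions at once. It can still focus on average. A round electrostatic lens works in this way, and our model places such a lens between two centres. Symmetry will control one transversal direction and the lens the other two.

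### 2.2 Pilot model

Take $k\ge2$ distinct points $p_j\in\mathbb R^3$ with sum zero, and put

$$
V=\sum_j\frac1{2|x-p_j|},\qquad g_Y=V|dx|^2+V^{-1}\vartheta^2,\qquad d\vartheta=*dV .
\tag{2.1}
$$

Here $\vartheta$ is a connection on a circle bundle over $\mathbb R^3\setminus\{p_j\}$. We use the following standard facts [GH, Kr].

**(2.2)** Adding one point over each $p_j$ gives a complete smooth hyperkähler manifold $Y$. The circle acts by isometries and fixes the added points. At these points the half-turn $\iota$ has differential $-\mathrm{Id}$.

**(2.3)** The end of $Y$ can be identified with $\{r>r_0\}\subset\mathbb C^2/\mathbb Z_k$, where $\mathbb Z_k\subset SU(2)$, so that its Kähler forms and the flat ones satisfy $\nabla^j(\omega_i^Y-\omega_i^0)=O(r^{-4-j})$ for $i=1,2,3$ and all $j$.

We choose the six centres

$$(0,0,\pm1),\qquad(\pm a,0,0),\qquad(0,\pm a,0),\qquad a>0.$$

On the segment $\{(0,0,z):|z|<1\}$,

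$$V=\frac1{1-z^2}+\frac2{\sqrt{z^2+a^2}}.$$

Let $\Sigma\subset Y$ be the preimage of the closed segment.

The quarter-turn about the $z$-axis preserves $V$. It therefore lifts to an isometry $T$ that preserves $\vartheta$ and commutes with the circle. Normalize $T$ to fix one point over the open segment. It then fixes $\Sigma$ pointwise and rotates the normal planes by $\pi/2$. So $\Sigma$ is a component of the fixed set of $T$, and is a totally geodesic sphere of revolution.

Put $z=-\cos\tau$. The metric of $\Sigma$ is $ds^2+f^2d\theta^2$, where

$$
ds=\nu\,d\tau,\qquad f=\frac{\sin\tau}{\nu},\qquad \nu^2=1+\frac{2\sin^2\tau}{\sqrt{\cos^2\tau+a^2}} .
\tag{2.4}
$$

Let $\ell=\int_0^\pi\nu\,d\tau$. A full meridian $\Gamma$ is a simple closed geodesic of $Y$, of length $L=2\ell$. Dots will denote $d/ds$.

The Jacobi operator along $\Gamma$ is symmetric and commutes with $dT$. Hence it is a scalar $K(s)$ on the normal planes of $\Sigma$. Its remaining eigenvalue is the Gauss curvature $-\ddot f/f$ of $\Sigma$. Since $\operatorname{Ric}=0$, each component of a Jacobi field normal to $\Sigma$ satisfies, in a parallel frame,

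$$
\ddot J+KJ=0,\qquad K=\frac{\ddot f}{2f}.
\tag{2.5}
$$

By (2.4), $K$ is smooth and $\ell$-periodic.

Parallel frames along $\Gamma$ are $L$-periodic. Indeed, if $E$ is parallel and the poles are at $s=0$ and $s=\ell$, then (2.2) gives $d\iota\,E(s)=-E(-s)=-E(2\ell-s)$.

**Proposition 2.1.** *One can choose $a$ so that the monodromy of (2.5) over the period $\ell$ has eigenvalues $e^{\pm i\alpha}$, where*

$$
|e^{2in\alpha}-1|\ge cn^{-2}\quad\text{for all }n\ge1,\qquad c>0,\quad\alpha\in\mathbb R.
\tag{2.6}
$$

*Proof.* Let $E_0(a)<E_1(a)$ be the lowest periodic and antiperiodic eigenvalues of $-\partial_s^2-K$ with period $\ell$. They are continuous in $a\in(0,\infty]$. At $a=\infty$ we have $f=\sin s$, so $K=-\frac12$ and $E_0=\frac12$.

Now let $a\to0$. By (2.4), the region $|z|\ge\frac12$ contributes $O(1)$ to $\int_0^\ell K\,ds$. In the remaining region use $f=V^{-1/2}$ and $\ddot f/f=\frac{d}{ds}(\dot f/f)+(\dot f/f)^2$. This gives

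$$\int_0^\ell K\,ds=\frac18\int_{-1/2}^{1/2}V^{-5/2}(V')^2\,dz+O(1).$$

The integrand converges for $z\ne0$ to a function comparable with $|z|^{-3/2}$ near zero. By Fatou's lemma the integral tends to $+\infty$. Testing with a constant function shows that $E_0(a_1)<0$ for some $a_1>0$.

Let $a_*$ be the first zero of $E_0$ to the right of $a_1$. For $a$ slightly below $a_*$ we have $E_0(a)<0<E_1(a)$, so zero lies inside the first band of this Hill operator. The half-trace of the monodromy is then $\cos\alpha\in(-1,1)$, and it tends to $1$ as $a\uparrow a_*$. Thus $\alpha$ takes all sufficiently small positive values, and almost all of them satisfy (2.6). $\square$

Fix such an $a$.

### 2.3 Quasimodes

The circle action makes the Poincaré map of $\Gamma$ degenerate. We therefore construct a beam that closes up only after averaging over the circle.

*Proof of Proposition 1.4.*

**Coordinates.** Move the origin of $s$ to the point where $\Gamma$ crosses $z=0$ upwards. On a circle-invariant neighbourhood $\mathcal U$ of this point, use

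$$s=\int_0^zV(0,0,z')^{1/2}dz',\qquad y'=(x_1,x_2),\qquad y_3=\theta .$$

Define the section $\theta=0$ by lifting horizontally, first along the axis and then along perpendicular rays. In these coordinates the circle translates $y_3$, and $T$ rotates $y'$.

Extend the part of this chart near $y=0$, $|s|\le2\epsilon$, to tubular coordinates $(s,y)$ around $\Gamma$. Here $s\in\mathbb R/L\mathbb Z$ is arclength on $\Gamma=\{y=0\}$, and $\partial_{y_j}\perp\dot\Gamma$. For the extension, choose a periodic normal frame and use the exponential map of an auxiliary metric that is Euclidean in the original chart near the arc.

Let $P=-h^2\Delta$. We identify functions with half-densities, so that $P$ is symmetric with respect to $ds\,dy$. Since $\Gamma$ is a geodesic, $g^{ss}=1+O(|y|^2)$ and $g^{sj}=O(|y|)$. Substituting $y=h^{1/2}Z$ gives the Taylor expansion

$$
h^{-1}e^{-is/h}(P-1)e^{is/h}\sim\sum_{j\ge0}h^{j/2}\mathcal L_j,\qquad \mathcal L_0=2D_s+q^w(s,Z,D_Z)+c(s).
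\tag{2.7}
$$

Here $c$ is real, and $q$ is a real quadratic form such that $q/2$ generates the linearized geodesic flow. The $\mathcal L_j$ are differential operators whose coefficients are periodic in $s$ and polynomial in $Z$. For $|s|<2\epsilon$ these coefficients do not depend on $Z_3$.

**The leading monodromy.** The evolution $\mathcal L_0v=0$ preserves $\mathscr S(\mathbb R^3)$. Up to a unimodular constant, its period map is the metaplectic operator of the linear Poincaré map.

The Poincaré map commutes with $T$, so it splits into a $Z'$-part and a $Z_3$-part. The latter fixes the vector given by the Killing field $\partial_\theta$, and is therefore a shear. The period map thus has the form

$$M\otimes e^{ibD_{Z_3}^2},\qquad b\in\mathbb R.$$

The $Z'$-part consists of two identical copies of the monodromy of (2.5) over $2\ell$. Hence $M$ is conjugate, by a metaplectic operator, to $e^{i\kappa}e^{\pm2i\alpha\mathsf N}$. Here $\kappa\in\mathbb R$ and $\mathsf N$ is the number operator on $L^2(\mathbb R^2)$.

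Let $w_0$ be the eigenfunction of $M$ corresponding to $\mathsf N=0$. Hermite expansion and (2.6) give:

**(2.8)** The operator $M-e^{i\kappa}$ is invertible on $\mathscr S(\mathbb R^2)\cap w_0^\perp$.

**Higher terms.** Write $Iv=\int v\,dZ_3$, and fix $\phi\in\mathscr S(\mathbb R)$ with integral $1$. Note that $Ie^{ibD_{Z_3}^2}=I$. We seek formal series

$$v=\sum_{j\ge0}h^{j/2}v_j(s,Z),\qquad \beta=\sum_{j\ge1}h^{j/2}\beta_j,$$

with $s\in\mathbb R$ and $\beta_j\in\mathbb C$, such that

$$
\Big(\sum_jh^{j/2}\mathcal L_j-\beta\Big)v=0,\qquad v_j(0)=w_j\otimes\phi,\qquad Iv_j(L)=e^{i\kappa}w_j .
\tag{2.9}
$$

For $j=0$ this holds by the choice of $w_0$. At order $j\ge1$ the equation is $\mathcal L_0v_j=\beta_jv_0+F_j$, where $F_j$ is already known. Duhamel's formula gives

$$Iv_j(L)=Mw_j+\tfrac{iL}{2}\beta_je^{i\kappa}w_0+F_j',$$

with a known $F_j'\in\mathscr S(\mathbb R^2)$. Choose $\beta_j$ so that the sum of the last two terms is orthogonal to $w_0$. Then (2.8) provides $w_j$.

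For $|s|<2\epsilon$, both $Iv(s)$ and $Iv(s+L)$ solve the formal equation obtained from (2.9) by setting $D_{Z_3}=0$. Uniqueness for its Cauchy problem gives

$$
Iv_j(s+L)=e^{i\kappa}Iv_j(s)\qquad(|s|<2\epsilon,\ j\ge0).
\tag{2.10}
$$

**Closing the beam.** Let $h\to0$ along the sequence on which $e^{iL/h+i\kappa}=1$. Truncate both series at $j=J$, and put

$$B(s,y)=e^{is/h}\chi(y)\,v(s,h^{-1/2}y),\qquad E=1+h\beta ,$$

where $\chi$ is a cutoff with small support, equal to $1$ near zero. Then $(P-E)B=O(h^{J/2})$ on bounded intervals of $s$.

Take a smooth $\psi(s)$ equal to $0$ for $s\le-\epsilon$ and to $1$ for $s\ge\epsilon$. Let $\tilde u$ be the $L$-periodization of $\psi(s)(1-\psi(s-L))B$, regarded as a function on $Y$. Then

$$(P-E)\tilde u=[P,\psi]\big(B(s,y)-B(s+L,y)\big)+O(h^{J/2}),$$

where the first term is supported in $|s|\le\epsilon$.

Let $u$ be the circle average of $\tilde u$. Averaging commutes with $P$, and on $\mathcal U$ it commutes with $[P,\psi]$. By (2.10), the $y_3$-integral of $B(s,y)-B(s+L,y)$ is $O(h^\infty)$ with all derivatives. Therefore

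$$
\|(P-E)u\|_2\le C_Jh^{J/2}.
\tag{2.11}
$$

**The average is not small.** On $\mathcal U$ put $B_0=(2\pi)^{-1}\int B\,dy_3$. Its leading term is $(2\pi)^{-1}h^{1/2}e^{is/h}Iv_0(s,h^{-1/2}y')$. Fix a nonzero cutoff $\zeta(s)\ge0$ supported in $|s|<\epsilon$. Since $\zeta B_0$ is circle-invariant,

$$\langle u,\zeta B_0\rangle=\langle\tilde u,\zeta B_0\rangle .$$

The geodesic crosses $\mathcal U$ twice. The upward crossing contributes $\int\zeta|B_0|^2+O(h^\infty)\asymp h^2$.

At the downward crossing, the phases of $\tilde u$ and $B_0$ have opposite derivatives along $\Gamma$. Each derivative of an amplitude costs at most $h^{-1/2}$, so integration by parts makes this contribution $O(h^\infty)$. Since $\|\zeta B_0\|_2\asymp h$, we conclude that $\|u\|_2\ge ch$.

Finally, $P$ is symmetric, so (2.11) remains true with $\operatorname{Re}E$ in place of $E$. For large $J$, the function $u/\|u\|_2$ and the number $\mu=h^{-1}(\operatorname{Re}E)^{1/2}$ satisfy (1.6). The support lies in a fixed compact neighbourhood of $\Sigma$. $\square$

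## 3. Eigenfunctions near the orbifold limit

### 3.1 Preliminary analysis

We keep $Y$ at unit size and place it in a closed manifold of diameter about $R$. We will take $\mu$ to be a small power of $R$. The relative spacing of the eigenvalues near $\mu$ is then roughly $R^{-4}$, so the metric must be controlled to almost this accuracy.

Let $X$ be the quotient of $(\mathbb C/\mathbb Z[e^{i\pi/3}])^2$ by the group $\mathbb Z_6$ generated by $\operatorname{diag}(e^{i\pi/3},e^{-i\pi/3})$. This flat hyperkähler orbifold has one singular point of type $\mathbb C^2/\mathbb Z_6$. The others have type $\mathbb C^2/\mathbb Z_2$ or $\mathbb C^2/\mathbb Z_3$. Scale $X$ so that the balls of radius $4$ about these points are disjoint cones.

Dilate $X$ by $R$. At the $\mathbb Z_6$ point insert $Y$, and at the other singular points insert fixed spaces (2.1) with two or three centres. By (2.3) and radial integration from infinity, on each end we have $\omega_i^Y-\omega_i^0=db_i$ with $\nabla^jb_i=O(r^{-3-j})$. Join the Kähler forms by

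$$\omega_i=\omega_i^0+d\big(\chi(r/R)\,b_i\big),$$

where now $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. This gives a closed manifold $M_R$ with three closed $2$-forms.

There is a unique metric $g_R$ for which the $\omega_i$ are self-dual and

$$\tfrac12\,\omega_i\wedge\omega_j=Q_{ij}\,d\mathrm{vol},\qquad\det Q=1 .$$

It equals the model metric on each region $r\le R$. The matrix $Q-\mathrm{Id}$ and the tensors $\nabla\omega_i$ are supported in $R\le r\le2R$, and satisfy

$$
\nabla^j(Q-\mathrm{Id})=O(R^{-4-j}),\qquad\nabla^{j+1}\omega_i=O(R^{-5-j}).
\tag{3.1}
$$

We use two standard facts [Do; Fo, §2]. A closed triple with $Q=\mathrm{Id}$ defines a hyperkähler, hence Ricci-flat, metric. A closed hyperkähler $4$-manifold is a torus or a K3 surface.

### 3.2 Construction of the metric

**Proposition 3.1.** *Fix $0<\sigma<1$. For all large $R$, the manifold $M_R$ is a K3 manifold and carries a hyperkähler metric $\hat g_R$ such that*

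$$
|\hat g_R-g_R|+|\nabla(\hat g_R-g_R)|\le C_\sigma R^{-4+\sigma}.
\tag{3.2}
$$

*Proof.* Let $\varrho\ge1$ be comparable with $1$ on the cores of the inserted spaces, with $r$ on their ends, and with $R$ elsewhere. For a tensor $F$ put

$$\|F\|_{m,\delta}=\sup_x\varrho^{-\delta}\Big(\sum_{j\le m}\varrho^j|\nabla^jF|+\varrho^{m+1/2}[\nabla^mF]_{1/2,\,B(x,c\varrho)}\Big),$$

where the bracket is the Hölder seminorm. Abbreviate $\|\cdot\|_{1,-\sigma}$ to $\|\cdot\|_*$. Since $\varrho\ge1$, we have $\|FF'\|_*\le C\|F\|_*\|F'\|_*$. All constants are independent of large $R$.

**A scalar estimate.** We claim that

$$
\|d\phi\|_{2,1-\sigma}\le C\|\Delta\phi\|_* .
\tag{3.3}
$$

By the Schauder estimates it suffices to bound $\sup\varrho^{\sigma-1}|d\phi|$. Suppose this fails. Then there are $R_n\to\infty$ and $\phi_n$ with $\|\Delta\phi_n\|_*\to0$, for which the supremum equals $1$ and is attained at $x_n$.

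Divide lengths by $\varrho(x_n)$, and divide $\phi_n-\phi_n(x_n)$ by $\varrho(x_n)^{2-\sigma}$. A subsequence converges locally in $C^2$ to a nonconstant harmonic function $\phi$. There are three possible limit spaces.

(a) *The regular part of $X$, up to scale.* Here $\phi$ is bounded. It extends harmonically to the covering torus, and so is constant.

(b) *A punctured cone $(\mathbb C^2\setminus0)/\mathbb Z_k$.* Here $|d\phi|\le Cr^{1-\sigma}$. The lift of $\phi$ extends over the origin and has subquadratic growth, so it is affine. As $\mathbb Z_k$ preserves no nonzero linear function, $\phi$ is constant.

(c) *One of the inserted spaces.* Here $\nabla^j\phi=O(r^{2-\sigma-j})$. Cut $\phi$ off to the end and lift it to $\mathbb R^4$. By (2.3), its Euclidean Laplacian is $O(r^{-4-\sigma})$, and the Newton potential of this Laplacian tends to zero at infinity. Subtracting the potential leaves an invariant entire harmonic function of subquadratic growth, which is constant as in (b). So $\phi$ has a limit at infinity, and it is constant by the maximum principle.

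Each case is a contradiction, which proves (3.3).

**Closed forms with prescribed self-dual part.** Since $\omega_j$ is closed and self-dual, $d^*(\phi\omega_j)=-*(d\phi\wedge\omega_j)$. Differentiating gives

$$
2\big(dd^*(\phi\omega_j)\big)^+=-(\Delta\phi)\,\omega_j+\nabla\omega_j\cdot d\phi ,
\tag{3.4}
$$

where the dot is a universal contraction.

Let $\xi=\sum f_j\omega_j$ be self-dual, and let $\bar f_j$ be the mean of $f_j$. Then $|\bar f_j|\le CR^{-\sigma}\|\xi\|_*$, so $\|\bar f_j\|_*\le C\|\xi\|_*$. Solve $-\Delta\phi_j=f_j-\bar f_j$ and put

$$G_0\xi=\sum_j\big(2dd^*(\phi_j\omega_j)+\bar f_j\omega_j\big).$$

This form is closed. By (3.1), (3.3) and (3.4),

$$\|G_0\xi\|_*\le C\|\xi\|_*,\qquad\|(G_0\xi)^+-\xi\|_*\le CR^{-4}\|\xi\|_* .$$

A Neumann series gives a uniformly bounded operator $G$ such that $dG\xi=0$ and $(G\xi)^+=\xi$.

**The nonlinear equation.** For a symmetric matrix function $A$, put $\eta_i=G(\sum_jA_{ij}\omega_j)$. Define $S(A)$ by $\frac12\eta_i^-\wedge\eta_j^-=S(A)_{ij}\,d\mathrm{vol}$. The closed triple $\omega+\eta$ is hyperkähler if

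$$(\mathrm{Id}+A)Q(\mathrm{Id}+A)+S(A)=\mathrm{Id}.$$

With $W=\mathrm{Id}-Q$, this becomes

$$
2A=W+AW+WA-AQA-S(A).
\tag{3.5}
$$

By (3.1), $\|W\|_*\le CR^{-4+\sigma}$, and $S$ is a uniformly bounded quadratic map. The contraction principle therefore gives a solution with $\|A\|_*+\|\eta\|_*\le CR^{-4+\sigma}$. This implies (3.2).

Each $\eta_i$ is the sum of $da_i$, with $d^*a_i=0$, and a constant combination of the $\omega_j$. Equation (3.5) expresses $\eta^+$ as a smooth function of $\eta^-$ with small derivative. The resulting system for the $a_i$ is elliptic, so the solution is smooth.

Finally, the closed form $\omega_3$ has nonzero integral over the sphere $\Sigma$, so $M_R$ is not a torus. $\square$

### 3.3 Counting eigenvalues in a narrow window

A quasimode may be spread over many eigenfunctions. We exclude this for some $R$ by letting $R$ vary: $\mu$ stays fixed while almost all eigenvalues move.

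Let $\lambda_j(R)$ be the frequencies of $g_R$ in increasing order. For $\mu\ge1$ and $0<\varepsilon<\frac12$, put

$$n(R)=\#\{j:|\log(\lambda_j(R)/\mu)|<\varepsilon\}.$$

**Proposition 3.2.** *For every large $R_0$ there is $R\in[R_0,2R_0]$ such that*

$$
n(R)\le C\mu^4(\varepsilon R_0^4+\log R_0).
\tag{3.6}
$$

*Proof.* The metrics $g_R$ have uniformly bounded geometry. Local elliptic estimates at the scale $\mu^{-1}$ give

$$
\sum_{\lambda_j\le2\mu}\big(|u_j(x)|^2+\mu^{-2}|\nabla u_j(x)|^2\big)\le C\mu^4 .
\tag{3.7}
$$

In particular, at most $C\mu^4R^4$ frequencies are below $2\mu$.

Put $t=\log R$, and let dots now denote $d/dt$. Identify $M_R$ with $M_{Re^\tau}$, for small $\tau$, by the flow of a fixed vector field that vanishes on the cores and equals $r\partial_r$ for large $r$. On the flat part continue this identification by dilation. By (2.3) and the construction of $g_R$,

$$|\dot g-2g|\le C\varrho^{-4}.$$

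The $\lambda_j$ are locally Lipschitz in $t$. For almost every $t$, first-order perturbation theory provides a real orthonormal eigenbasis such that

$$\frac d{dt}\lambda_j^2=\int\Big(-\dot g(\nabla u_j,\nabla u_j)+\tfrac12\operatorname{tr}\dot g\,\big(|\nabla u_j|^2-\lambda_j^2u_j^2\big)\Big).$$

The part $2g$ of $\dot g$ contributes exactly $-2\lambda_j^2$. Using (3.7) and $\int\varrho^{-4}\le C\log R$, we obtain

$$
\sum_{\mu/2\le\lambda_j\le2\mu}\big|\dot\lambda_j/\lambda_j+1\big|\le C\mu^4\log R .
\tag{3.8}
$$

Let $\Phi$ be the continuous function equal to $2\varepsilon$ on $[-\infty,-\varepsilon]$, equal to $0$ on $[\varepsilon,\infty)$, and linear in between. The sum $F(t)=\sum_j\Phi(\log(\lambda_j/\mu))$ satisfies $0\le F\le C\varepsilon\mu^4R^4$. By (3.8),

$$\dot F=n(R)+O(\mu^4\log R)\quad\text{almost everywhere}.$$

Integration over $\log R_0\le t\le\log2R_0$ proves (3.6). $\square$

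### 3.4 Calculations and proof of the main theorem

*Proof of Theorem 1.2.* Fix $0<\sigma<1$ and $N\ge4/\sigma$. Take $v$ and a large $\mu$ from Proposition 1.4, and put

$$R_0=\mu^{1/\sigma},\qquad\varepsilon=R_0^{-4+2\sigma}.$$

Choose $R$ by Proposition 3.2, so that $n(R)\le CR^{6\sigma}$. Regard $v$ as a function on $M_R$, and let hats refer to $\hat g_R$.

By (3.2) and the min-max principle, $|\log(\hat\lambda_j/\lambda_j)|\le CR^{-4+\sigma}<\varepsilon/2$ for all nonzero frequencies. Hence the window

$$\mathcal W=\{\lambda:|\log(\lambda/\mu)|<\varepsilon/2\}$$

contains at most $CR^{6\sigma}$ frequencies of $\hat g_R$.

Elliptic regularity on $Y$ gives $\|v\|_{H^2}\le C\mu^2$. By (1.6) and (3.2),

$$\|(\hat\Delta+\mu^2)v\|_2\le C\mu^2R^{-4+\sigma}.$$

Outside $\mathcal W$ we have $|\lambda^2-\mu^2|\ge c\varepsilon\mu^2$. The spectral component of $v$ outside $\mathcal W$ therefore has norm $O(R^{-\sigma})$. Consequently some normalized eigenfunction $u$ of $\hat g_R$, with frequency in $\mathcal W$, satisfies

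$$
\int_{\mathcal K}|u|^2\ge c\,|\langle u,v\rangle|^2\ge c'R^{-6\sigma}.
\tag{3.9}
$$

Now rescale $\hat g_R$ to volume one. Before rescaling, the volume is comparable with $R^4$ and the diameter with $R$. For large $R$ the constants here do not depend on $\sigma$, so the new diameter is uniformly bounded. The frequency of $u$ becomes

$$\lambda\asymp\mu R\asymp R^{1+\sigma}.$$

The set $\mathcal K$ now lies in a ball of radius $C/R\le\lambda^{-1+\sigma}$, and by (3.9) its mass is at least $\lambda^{-6\sigma}$ when $\mu$ is large. Letting $\sigma\to0$, with $\mu$ sufficiently large at each step, proves (1.4).

By Bishop's inequality, a ball of radius $r$ has volume at most $Cr^4$. Hölder's inequality then turns (1.4) into the lower bound in (1.5). The upper bound is (1.2). $\square$

### 3.5 Generalizations

**Theorem 3.3.** *Let $d\ge4$ and $m=\lfloor d/4\rfloor$. There are closed Ricci-flat $d$-manifolds of volume one and bounded diameter, with normalized eigenfunctions of frequencies $\lambda\to\infty$, such that*

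$$\|u\|_p=\lambda^{4m(\frac12-\frac1p)+o(1)}\qquad(2\le p\le\infty).$$

*In particular:*

*(i) if $4$ divides $d$, the exponents in (1.2) are optimal for all $p$;*

*(ii) for every $d\ge4$ and $2<p\le\frac{2(d+1)}{d-1}$, Sogge's bound $\|u\|_p\le C\lambda^{\frac{d-1}2(\frac12-\frac1p)}$ is not uniform under (1.1).*

*Proof.* Take the product of $m$ copies of the manifold in Theorem 1.2 with a flat torus of dimension $d-4m$ and volume one. Use the eigenfunction $u_k\otimes\dots\otimes u_k\otimes1$. For (ii), note that $4m>(d-1)/2$. $\square$

**Problem 3.4.** Determine the optimal uniform $L^\infty$ exponent under (1.1) when $d>4$ is not divisible by $4$. Product examples do not settle this, since waves can escape along the flat factor.

## References

[BL] V. M. Babich, V. F. Lazutkin, *Eigenfunctions concentrated near a closed geodesic*, Topics in Math. Physics 2 (1968), 9–18.

[Dn] H. Donnelly, *Bounds for eigenfunctions of the Laplacian on compact Riemannian manifolds*, J. Funct. Anal. 187 (2001), 247–261.

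[Do] S. K. Donaldson, *Two-forms on four-manifolds and elliptic equations*, in: Inspired by S. S. Chern, World Scientific, 2006, 153–172.

[Fo] L. Foscolo, *ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface*, arXiv:1603.06315.

[GD] P. Gao, M. R. Douglas, *Geodesics on Calabi–Yau manifolds and winding states in nonlinear sigma models*, arXiv:1301.1687.

[GH] G. W. Gibbons, S. W. Hawking, *Gravitational multi-instantons*, Phys. Lett. B 78 (1978), 430–432.

[Ha] A. Hassell, *Ergodic billiards that are not quantum unique ergodic*, Ann. of Math. 171 (2010), 605–618.

[Hö] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968), 193–218.

[Iv] V. Ivrii, *Short loops and pointwise spectral asymptotics*, arXiv:1005.0713.

[Ji] T. Jiang, *The Kummer construction of Calabi–Yau and hyper-Kähler metrics on the K3 surface, and large families of volume non-collapsed limiting compact hyper-Kähler orbifolds*, arXiv:2501.08491.

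[JN] W. Jiang, A. Naber, *$L^2$ curvature bounds on manifolds with bounded Ricci curvature*, Ann. of Math. 193 (2021), 107–222.

[KST] H. Koch, H. F. Smith, D. Tataru, *Sharp $L^q$ bounds on spectral clusters for Hölder metrics*, Math. Res. Lett. 14 (2007), 77–85.

[Kr] P. B. Kronheimer, *The construction of ALE spaces as hyper-Kähler quotients*, J. Differential Geom. 29 (1989), 665–683.

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986), 153–201.

[Ly] J. O. Lye, *Geodesics on a K3 surface near the orbifold limit*, arXiv:2209.04814.

[Ol] G. Oliveira, *Electrostatics and geodesics on K3 surfaces*, arXiv:2302.08354.

[Ra] J. V. Ralston, *On the construction of quasimodes associated with stable periodic orbits*, Comm. Math. Phys. 51 (1976), 219–242.

[Sm] H. F. Smith, *Sharp $L^2$–$L^q$ bounds on spectral projectors for low regularity metrics*, Math. Res. Lett. 13 (2006), 967–974.

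[So] C. D. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988), 123–138.
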